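\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\singsupp}{\operatorname{sing\,supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Surjectivity of differential operators is undecidable]{Surjectivity of differential operators with constant coefficients is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether a linear differential operator $P(D)$ with constant rational coefficients is surjective on $C^\infty(X)$, or on $\mathscr{D}'(X)$. This remains true if $X$ is the complement of a straight line in $\R^{61}$ and the principal part of $P$ is a fixed monomial. Hence the problem of characterizing $P$-convexity for supports has no effective solution. More precisely, to each polynomial $q$ in $r$ variables we attach an operator in $6r+1$ variables which is surjective if and only if $q$ has no zero with non-zero integer coordinates. It also follows that already in $\R^7$ surjectivity is not a semialgebraic condition on the coefficients.
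\end{abstract}

\maketitle

\section{Introduction}

Let $P\neq 0$ be a polynomial in $n$ variables and let $X\subseteq\R^n$ be open. Malgrange \cite{Malgrange} proved that $P(D)u=f$ has a solution $u\in C^\infty(X)$ for every $f\in C^\infty(X)$ precisely when $X$ is $P$-convex for supports. This means that all $v\in\mathscr{E}'(X)$ for which $P(-D)v$ is supported in a given compact subset of $X$ have their supports in one compact subset of $X$. By a theorem of H\"ormander \cite{Hoermander62}, surjectivity on $\mathscr{D}'(X)$ is equivalent to this property together with its analogue for singular supports.

These conditions quantify over all distributions with compact support, and it has been a problem ever since to replace them by conditions which can be read off from $P$ and $X$. For supports, this has been done for convex sets, for elliptic operators, and for all operators in the plane \cite[Section 10.8]{Hoermander}. In the plane the same condition governs surjectivity on $\mathscr{D}'(X)$ \cite{Kalmes11}. In higher dimensions there are characterizations for the wave operator by Persson \cite{Persson}, for real principal type under assumptions on the boundary by Tintarev \cite{Tintarev}, for operators which are elliptic along a subspace by Nakane \cite{Nakane}, and for operators with a single characteristic direction by Kalmes \cite{Kalmes}. Very recently, Cia\'s and Kalmes \cite{CiasKalmes} settled a class containing all semi-elliptic operators. Both \cite{Kalmes} and \cite{CiasKalmes} point out that the general case is wide open.

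We prove that the general problem has no effective solution. Given a non-zero polynomial $q$ in $r$ variables and $n\geq 6r+1$, we construct a polynomial $P$ in $n$ variables such that for $X=\R^n\setminus\R e_1$
\begin{align*}
P(D)\text{ is surjective on }C^\infty(X)&\iff P(D)\text{ is surjective on }\mathscr{D}'(X)\\
&\iff q\text{ has no zero in }(\Z\setminus\{0\})^r.
\end{align*}
This is Theorem \ref{main}, which also covers certain bounded polyhedra and certain domains with real analytic boundary. By the negative solution of Hilbert's tenth problem \cite{Matiyasevich}, in the form given by Sun \cite{Sun}, surjectivity is therefore undecidable for $n\geq 61$, even among operators with the same principal part (Corollary \ref{undecidable}). For $n\geq 7$ it is not a semialgebraic property of $P$ (Corollary \ref{semialgebraic}). In particular, no criterion which is a first order statement about real numbers can describe it. This separates surjectivity from ellipticity, hypoellipticity and hyperbolicity, all of which are decidable by Tarski's theorem \cite{Tarski}.

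Undecidable problems are known for algebraic differential equations and for linear equations with polynomial coefficients, see Adler \cite{Adler} and Denef and Lipshitz \cite{DenefLipshitz}. In the linear case integers enter as eigenvalues of the operators $x_j\partial_j$. Nothing of this kind is available for constant coefficients, and here the integers come from the global geometry of the variety $\{P=0\}$. The obstruction to surjectivity on $\R^n\setminus\R e_1$ is a zero solution whose support is bounded in the direction of $e_1$. Suitable algebraic curves in $\{P=0\}$ produce such solutions, and suitable plurisubharmonic functions exclude them. We construct varieties for which one of the two always exists, the curves being the graphs of multiplication by integers on an elliptic curve.

Several ingredients have a history. Plurisubharmonic functions on $\{P=0\}$ were brought into solvability questions by H\"ormander \cite{Hoermander73} and by Meise, Taylor, and Vogt \cite{MTV}. The cut-off functions in Lemma \ref{calculus} are a variant of those of Ehrenpreis. Encoding integers by the endomorphisms of an elliptic curve and their slopes at the origin is an idea of Denef \cite{Denef}. The manifolds of section \ref{varieties} are built from Serre's example of an algebraic surface which is Stein but not affine \cite[Chapter VI]{Hartshorne}, and the polynomials $A$, $B$ used there are of the kind familiar from Krichever's work \cite{Krichever}.

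Section \ref{conditions} contains conditions for and against $P$-convexity of cylinders, valid for arbitrary $P$. In section \ref{varieties} we construct the required curves and plurisubharmonic functions for one unknown. In section \ref{diophantine} we pass to Diophantine equations and prove the results stated above. Our notation for distributions and differential operators follows \cite{Hoermander}. The letter $C$ denotes constants which may change from line to line.

\section{Conditions for $P$-convexity of cylinders}\label{conditions}

We write the points of $\R^n$ as $(s,x)\in\R\times\R^d$ with $x=(x',x_d)$, and the dual complex variables as $(\tau,z)$ with $z=(z',z_d)$. We consider open sets
\begin{equation}\label{cylinder}
X=X_0\cap(\R\times Y),\qquad X_0\subseteq\R^n\text{ open and convex},\quad Y\subseteq\R^d\text{ open}.
\end{equation}
Such a set is called \emph{grooved} if $0\in X_0$, $0\notin Y$, and $Y$ contains every $x\neq0$ with $x_d\geq 0$. Examples are $\R^n\setminus\R e_1$, the set $\{x_d>-|x'|^2\}$, and the part of the cube $(-1,1)^n$ where $x_d>-\max_{j<d}|x_j|$. Put
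\[\rho(\tau,z)=1+\frac{|z|}{1+|\tau|}.\]
A continuous function on an algebraic set is called plurisubharmonic if it is subharmonic along every holomorphic disc in this set.

\begin{definition}\label{barrier}
A polynomial $P\neq 0$ \emph{admits barriers} if there are a finite set $F\subseteq\C$, an affine algebraic set $Z$, and a finite surjective regular map
\[(\tau,z):Z\rightarrow\{P=0,\ \tau\notin F\}\]
with the following property. For each $\tau_0\notin F$ there is $C$ such that for each $c>0$ there are $R>0$ and a continuous plurisubharmonic function $\psi$ on $Z$ with
\begin{equation}\label{psi}
\psi\geq 0\text{ if }\tau=\tau_0,\qquad \psi\leq C\rho^{1/4}\text{ on }Z,\qquad \psi\leq C\rho^{1/4}-c\text{ if }|\tau|>R.
\end{equation}
\end{definition}

If $P$ admits barriers, then so does the polynomial $\overline{P}$ with conjugate coefficients. If two polynomials admit barriers, then so does their product: remove the fibres over both exceptional sets and take the disjoint union.

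\begin{theorem}\label{criteria}
Let $P\neq0$ be a polynomial and let $X$ be as in \eqref{cylinder}.
\begin{itemize}
\item[i)] Assume that $P$ admits barriers. If $B\subseteq\R^d$ is an open ball and $u\in\mathscr{D}'(\R\times B)$ solves $P(D)u=0$ and vanishes for large $|s|$, then $u=0$. Moreover, $X$ is $P$-convex for supports.
\item[ii)] Assume that $X$ is grooved and that $\{P=0\}$ contains an irreducible algebraic surface on which, for some $\gamma\in(0,1)$,
\[|z'|\leq C(1+|\tau|+|z_d|),\qquad |\Im z'|\leq C\big(|\Im\tau|+(1+|\tau|+|z_d|)^\gamma\big).\]
Then $X$ is not $P$-convex for supports.
\item[iii)] Assume that for some $\varepsilon>0$ we have $|P(\xi+\sigma)|\geq\varepsilon$ whenever $\xi\in\R^n$, $|\xi|\geq1/\varepsilon$, $\sigma\in\{0\}\times\C^d$, and $|\sigma|\leq\varepsilon|\xi|^{1/2}$. Then $X$ is $P$-convex for singular supports.
\end{itemize}
\end{theorem}

Part i) is the substantial one. We prepare its proof with two lemmas.

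\begin{lemma}\label{projection}
Let $A\subseteq\C\times\C^d$ be an algebraic set of dimension at most $k$. For all $k\times d$ matrices $L$ outside a proper algebraic subset there is $C$ with $|z|\leq C(1+|\tau|+|Lz|)$ on $A$.
\end{lemma}

\begin{proof}
The points at infinity of $A$ form a projective set of dimension at most $k-1$. For generic $L$ none of them satisfies $\tau=0$ and $Lz=0$. A sequence violating the inequality would accumulate at such a point.
\end{proof}

\begin{lemma}\label{calculus}
Let $Q$ be a polynomial on $\C^{1+k}$, let $B\subseteq\R^k$ be a ball about $0$, and let $u\in C^\infty(\R\times B)$ solve $Q(D)u=0$ and vanish for $|s|>T$. Put $\hat u(\tau,x)=\int e^{-is\tau}u(s,x)\,ds$. There are linear forms $\ell_{j,\tau}$, $j\geq1$, $\tau\in\C$, on the entire functions of order at most $1/4$ on $\C^k$ with the following properties.
\begin{itemize}
\item[i)] If $Q(\tau,\cdot)$ is square-free and $G$ vanishes on its zeros, then $\ell_{j,\tau}(G)=0$.
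\item[ii)] If $G$ is entire of order at most $1/4$ on $\C^{1+k}$, then $\tau\mapsto\ell_{j,\tau}(G(\tau,\cdot))$ is entire.
\item[iii)] $\lim_{j\to\infty}\ell_{j,\tau}(g)=g(D_x)\hat u(\tau,0)$ for every polynomial $g$.
\item[iv)] For each $a>0$ there is $C_a$ such that $|\ell_{j,\tau}(G)|\leq e^{C_aj}$ whenever $|\tau|=j$ and $|G(\xi)|\leq\exp(aj(1+|\xi|/j)^{1/4})$ for all $\xi\in\R^k$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K\subseteq B$ be a closed ball about $0$. Choose an even Gevrey function $\chi\geq0$ with support in $K$, integral $1$, and $|\hat\chi(\xi)|\leq C\exp(-|\xi|^{1/2})$. Define $\chi_j$ by $\hat\chi_j(\xi)=\hat\chi(\xi/j)^j$. Then $\chi_j\geq0$, $\supp\chi_j\subseteq K$, and $\chi_j\to\delta$ by the law of large numbers.

If $G=\sum c_\beta z^\beta$ has order at most $1/4$, then $\sum|c_\beta\xi^\beta|\leq C\exp(|\xi|^{1/3})$. Hence $G(D)\chi_j=\sum c_\beta D^\beta\chi_j$ converges in $\mathscr{D}(K)$ and has the Fourier transform $G\hat\chi_j$. Put
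\[\ell_{j,\tau}(G)=\int\hat u(\tau,-x)\,G(D)\chi_j(x)\,dx.\]
Properties ii) and iii) are clear. In i) we have $G=Q(\tau,\cdot)G_1$ with $G_1$ entire, and division by a polynomial does not increase the order. So i) follows from $Q(\tau,D_x)\hat u=0$. Finally, $|\hat u(\tau,x)|\leq Ce^{T|\tau|}$ for $x\in K$. In the situation of iv) this gives
\[|\ell_{j,\tau}(G)|\leq Ce^{Tj}j^k\int_{\R^k}\Big(C\exp\big(a(1+|\xi|)^{1/4}-|\xi|^{1/2}\big)\Big)^j\,d\xi\leq e^{C_aj},\]
because the function in the large parentheses is bounded and integrable.
\end{proof}

We shall use the extension theorem of Ohsawa and Takegoshi \cite{OT} in the following form, where $|f|^2$ denotes the volume form of a holomorphic form $f$ of top degree. \emph{Let $\Omega$ be a Stein manifold, $\varphi$ plurisubharmonic on $\Omega$, and $\sigma$ holomorphic on $\Omega$ with $d\sigma\neq0$ on $\Sigma=\{\sigma=0\}$. Let $f$ be a holomorphic form of top degree on $\Sigma$ for which the right hand side below is finite. Then there is a holomorphic form $\tilde f$ of top degree on $\Omega$ with $\tilde f=f\wedge d\sigma$ at the points of $\Sigma$ and}
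\begin{equation}\label{OT}
\int_\Omega\frac{e^{-\varphi}}{(1+|\sigma|^2)^2}\,|\tilde f|^2\leq C\int_\Sigma e^{-\varphi}|f|^2,
\end{equation}
\emph{where $C$ depends only on the dimension.}

\begin{proof}[Proof of Theorem \ref{criteria}]
i) Assume that there is a solution $u\neq0$ as in the statement.

\emph{Step 1: reduction to an irreducible hypersurface.} After regularizing and shrinking $B$, the smooth solutions on $\R\times B$ which vanish for $|s|>T$ form a non-zero module over $\C[\tau,z]$ for some $T$. Choose $u\neq0$ in this module whose annihilator $\mathfrak p$ is maximal among the annihilators of non-zero elements. Then $\mathfrak p$ is prime and contains $P$. It contains no non-zero polynomial in $\tau$ alone, since $u$ has compact support in $s$. Thus $\tau$ is not constant on the variety $A$ of $\mathfrak p$, and $k=\dim A$ satisfies $1\leq k\leq d$.

By Lemma \ref{projection} and a real linear change of the variables $x$, we may assume that $|z|\leq C(1+|\tau|+|(z_1,\ldots,z_k)|)$ on $A$. The projection to $\C^{1+k}$ then maps $A$ finitely onto a hypersurface $V=\{Q=0\}$, and it changes $\rho$ only by a bounded factor. Here $Q$ is an irreducible generator of $\mathfrak p\cap\C[\tau,z_1,\ldots,z_k]$. We may assume that $g=\partial Q/\partial z_k\neq0$. As $Q$ does not divide $g$, we have $g(D)u\neq0$. We translate so that $g(D)u(\cdot,0)\neq0$, restrict $u$ to $x_{k+1}=\ldots=x_d=0$, and shrink $B$. From now on $z\in\C^k$, and Lemma \ref{calculus} applies.

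\emph{Step 2: barriers on $V$.} Some irreducible subvariety $Z'$ of $Z$ is mapped finitely onto $A\cap\{\tau\notin F\}$, and hence onto $V\cap\{\tau\notin F\}$. Choose a multiple $\Delta$ of $g\prod_{t\in F}(\tau-t)$, not divisible by $Q$, such that $Z'\to V$ is an unramified covering over $V^\circ=V\cap\{\Delta\neq0\}$. Then $V^\circ$ is a Stein manifold on which $\omega=d\tau\wedge dz_1\wedge\ldots\wedge dz_{k-1}$ has no zeros.

Since $\dim(V\setminus V^\circ)<k$, the fibre $V^\circ_\tau$ is dense in $V_\tau$ for all but finitely many $\tau$. Call these values regular. For regular $\tau$ the polynomial $Q(\tau,\cdot)$ is square-free, because $g\neq0$ on $V^\circ_\tau$. Fix a regular $\tau_0\notin F$ with
\begin{equation}\label{nonzero}
g(\tau_0,D_x)\hat u(\tau_0,0)\neq0.
\end{equation}
Let $c>0$. Taking the maximum of a barrier over the fibres of $Z'\to V$, we obtain a continuous plurisubharmonic function $\psi$ on $V^\circ$ which satisfies \eqref{psi}. In particular,
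\begin{equation}\label{upper}
\psi\leq C_1(1+|z|^2)^{1/8},\qquad \psi\leq C_1(1+|z/\tau|^2)^{1/8}-c\quad\text{if }|\tau|>R.
\end{equation}
Here and in Step 3 all constants except $R$ are independent of $c$ and $j$.

\emph{Step 3: three extensions.} Put $m=1+|\tau|^2+|z|^2$ and let $j\geq1$. Apply \eqref{OT} on $V^\circ$ with $\sigma=\tau-\tau_0$, $\varphi=2j\psi+k\log m$, and the form $dz_1\wedge\ldots\wedge dz_{k-1}$. We have $\psi\geq0$ on $V^\circ_{\tau_0}$, and this fibre has at most $\deg Q$ sheets over $\C^{k-1}$. So we obtain a holomorphic function $f_j$ on $V^\circ$ with
\[f_j=1\text{ on }V^\circ_{\tau_0},\qquad \int_{V^\circ}|f_j|^2e^{-2j\psi}m^{-k-2}\,|\omega|^2\leq C.\]
Next apply \eqref{OT} twice with $\sigma=Q$ and the form $f_j\omega$, namely
\begin{align*}
&\text{on }\{\Delta\neq0\}&&\text{with }\varphi=2jC_1(1+|z|^2)^{1/8}+(k+2)\log m,\\
&\text{on }\{\Delta\neq0,\ |\tau|>R\}&&\text{with }\varphi=2jC_1(1+|z/\tau|^2)^{1/8}+(k+2)\log m.
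\end{align*}
Both sets are Stein and both weights are plurisubharmonic. By \eqref{upper}, the right hand side of \eqref{OT} is at most $C$ in the first case and at most $Ce^{-2cj}$ in the second. Since $\omega\wedge dQ=g\,d\tau\wedge dz$, we get holomorphic functions $G_j$ and $H_j$ which are equal to $gf_j$ on $V^\circ$, the latter for $|\tau|>R$. Being locally square integrable, they extend across $\{\Delta=0\}$.

Now use the mean value inequality on unit balls. It shows that $G_j$ is entire of order at most $1/4$. It also shows that for $|\tau|=j\geq R+2$ and some fixed $M$
\begin{align*}
|H_j(\tau,z)|&\leq C(j+|z|)^M\exp\big(-cj+Cj(1+|z|/j)^{1/4}\big)\\
&\leq C\exp\big(-cj+aj(1+|z|/j)^{1/4}\big)
\end{align*}
with a constant $a$. In the last step we used $j+|z|\leq(j(1+|z|/j)^{1/4})^4$.

\emph{Step 4: conclusion.} For large $j$ all $\tau$ with $|\tau|=j$ are regular, and $|\tau_0|<j$. By Lemma \ref{calculus} and the maximum principle,
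\begin{align*}
|\ell_{j,\tau_0}(g(\tau_0,\cdot))|=|\ell_{j,\tau_0}(G_j(\tau_0,\cdot))|&\leq\max_{|\tau|=j}|\ell_{j,\tau}(G_j(\tau,\cdot))|\\
&=\max_{|\tau|=j}|\ell_{j,\tau}(H_j(\tau,\cdot))|\leq Ce^{(C_a-c)j}.
\end{align*}
As $a$ does not depend on $c$, we may take $c>C_a$. Letting $j\to\infty$ contradicts \eqref{nonzero}. This proves the first assertion, and by reflection it holds for $P(-D)$ as well.

Let now $K\subseteq X$ be compact, let $K'\subseteq Y$ be its projection, and let $v\in\mathscr{E}'(X)$ satisfy $\supp P(-D)v\subseteq K$. By the first assertion, $\supp v\subseteq\R\times K'$. By \cite[Theorem 7.3.2]{Hoermander}, $\supp v$ also lies in the convex hull of $K$. The intersection of these two sets is a compact subset of $X$.

ii) The surface is a finite branched covering of the $(\tau,z_d)$-plane, say with $\nu$ sheets. Let $S(\tau,z_d,x')$ be the sum of $e^{-i\langle x',z'\rangle}$ over the points above $(\tau,z_d)$, counted with multiplicity. It is entire in $(\tau,z_d)$. Fix $\gamma'\in(\gamma,1)$ and a small $\varepsilon>0$. Let $g$ be a Gevrey function of index less than $1/\gamma'$ with support $[-\varepsilon,\varepsilon]\times[0,\varepsilon]$, and put
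\[u(s,x)=\int_{\R^2}e^{-i(s\tau+x_dz_d)}\,\hat g(-\tau,-z_d)\,S(\tau,z_d,x')\,d\tau\,dz_d.\]
In the Paley--Wiener estimate for $\hat g$ we gain the factor $\exp(-|\Re(\tau,z_d)|^{\gamma'})$. On the other hand, for bounded $x'$ and every $\delta>0$,
\[|S|\leq C_\delta\exp\big(C|x'||\Im\tau|+\delta|\Im(\tau,z_d)|+\delta|\Re(\tau,z_d)|^{\gamma'}\big),\]
and derivatives in $x'$ add only polynomial factors. Hence $u$ is smooth, $P(-D)u=0$, and by the Paley--Wiener theorem
\[\supp u\subseteq\{|s|\leq\varepsilon+C|x'|,\ 0\leq x_d\leq\varepsilon\}.\]
Moreover, $u(s,0,x_d)=4\pi^2\nu g(s,x_d)$, so that $0\in\supp u$.

Let $\chi\in\mathscr{D}(\{|x'|<\varepsilon\})$ be equal to $1$ for $|x'|\leq\varepsilon/2$. For $0<t\leq\varepsilon$ put $v_t(s,x)=\chi(x')u(s,x',x_d-t)$. If $\varepsilon$ is small, then $v_t\in\mathscr{D}(X)$ and all $P(-D)v_t$ are supported in the compact subset
\[\{|s|\leq(1+C)\varepsilon,\ \varepsilon/2\leq|x'|\leq\varepsilon,\ 0\leq x_d\leq2\varepsilon\}\]
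of $X$. But $(0,0,t)\in\supp v_t$ tends to $0\notin X$ as $t\to0$.

iii) By Cauchy's inequalities, $|\partial^\beta(1/P)(\xi)|\leq C_\beta|\xi|^{-|\beta|/2}$ for large real $\xi$ and all $\beta$ with $\beta_1=0$. Let $\chi\in\mathscr{D}(\R^n)$ be $1$ on a large ball. The inverse Fourier transform of $(1-\chi(\xi))/P(-\xi)$ is then a parametrix of $P(-D)$ which is smooth outside $\R e_1$. Therefore
\[\singsupp v\subseteq\singsupp P(-D)v+\R e_1,\qquad v\in\mathscr{E}'(\R^n).\]
We conclude as in i), now using \cite[Theorem 7.3.9]{Hoermander} for the convex hull.
\end{proof}

\section{Plurisubharmonic functions on a certain affine variety}\label{varieties}

Let $E=\C/\Lambda$ be the elliptic curve whose Weierstrass function satisfies $\wp'^2=4\wp^3-\wp-1$. Its $j$-invariant $-864/13$ is not an algebraic integer, so $E$ has no complex multiplication:
\begin{equation}\label{noCM}
\alpha\Lambda\subseteq\Lambda\quad\Longrightarrow\quad\alpha\in\Z.
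\end{equation}
From now on $x$ and $y$ denote points of $E$ or their representatives in $\C$. Consider the smooth affine variety
\[U=\{(\alpha,x,y,v)\}=\C^*\times(E\setminus\{0\})^2\times\C,\]
which is defined over $\Q$. On $U$ we put $h=\wp(y)$, $p=\wp(x)$, and
\[W=v-\frac{\wp'(y)}{2h},\qquad A=W^2-\alpha^2p,\qquad B=W^3-3\alpha^2pW-\alpha^3\wp'(x).\]
The nine components of
\[f=(\alpha,\ \alpha^{-1},\ p,\ v,\ h^3\alpha,\ h^3\alpha^{-1},\ h^2p,\ h^3A,\ h^3B)\]
are regular functions on $U$, and $(h,f):U\to\C^{10}$ is proper. We are interested in the growth of
\[\rho_0=1+\frac{|f|}{1+|h|^3}.\]

We first introduce better coordinates. Let $\zeta$ be the Weierstrass zeta function and $\kappa=\pi/\operatorname{area}(E)$. By Legendre's relation there is a constant $\kappa_0$ such that $\zeta_0(x)=\zeta(x)-\kappa_0x$ satisfies $\zeta_0(x+\omega)=\zeta_0(x)+\kappa\overline\omega$ for $\omega\in\Lambda$. Let $M$ be the quotient of $\C^*\times\C^3$ by
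\[(\alpha,x,y,w)\sim(\alpha,\,x+\omega,\,y+\omega',\,w+\kappa\overline{\omega'}-\kappa\alpha\overline\omega),\qquad\omega,\omega'\in\Lambda.\]
The substitution
\[w=v+\zeta_0(y)-\alpha\zeta_0(x)\]
identifies $U$ with the open subset $\{x,y\notin\Lambda\}$ of $M$. The function
\[\phi=w-\kappa\overline y+\kappa\alpha\overline x\]
is well defined on $M$, and $(\alpha,\phi):M\to\C^*\times\C$ is proper. In estimates we always use representatives $x,y$ of least modulus and the corresponding $w$. With this convention let
\[\mu=|\alpha|+\frac1{|\alpha|}+\frac{|y|+|w|}{|x|}.\]

\begin{lemma}\label{comparison}
We have $\mu\leq C\rho_0^3$ on $U$. Conversely, $\rho_0$ is bounded on every subset of $U$ on which $\mu$ is bounded.
\end{lemma}

\begin{proof}
For representatives of least modulus we have, uniformly,
\[\wp(x)=x^{-2}+O(|x|^2),\qquad\wp'(x)=-2x^{-3}+O(|x|),\qquad\zeta_0(x)=x^{-1}+O(|x|).\]
In particular, $|x|^{-2}\leq C(1+|p|)$. Fix $y_0>0$ so small that $|h|\geq\max\{1,|y|^{-2}/2\}$ for $|y|<y_0$.

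Let $|y|\geq y_0$. Then $h$, $\wp'(y)$ and $\zeta_0(y)$ are bounded, and $|\alpha|^{\pm1},|p|,|v|\leq C\rho_0$. This gives $|x|^{-1}\leq C\rho_0^{1/2}$, $|w|\leq C\rho_0^{3/2}$, and $\mu\leq C\rho_0^2$. If $\mu$ is bounded, then so are $1/|x|$ and $w$, hence $p$, $\wp'(x)$, $v$ and $f$.

Let $|y|<y_0$, and put $w_1=W-\alpha/x$. Then $w_1=w+O(|y|+|\alpha||x|)$, and
\begin{align*}
A&=A_1+O(|\alpha|^2),&A_1&=w_1(w_1+2\alpha/x),\\
B&=B_1+O(|\alpha|^3+|\alpha|^2|w_1|),&B_1&=w_1^2(w_1+3\alpha/x).
\end{align*}
The last five components of $f$ show that $|\alpha|^{\pm1},|y^2p|,|A|,|B|\leq C\rho_0$. From the identity $w_1^3=3w_1A_1-2B_1$ we get $|w_1|^3\leq C(\rho_0^2|w_1|+\rho_0^3)$, and so $|w_1|\leq C\rho_0$. Therefore
\[\Big|\frac{w_1}{x}\Big|=\frac{|A_1-w_1^2|}{2|\alpha|}\leq C\rho_0^3,\qquad\Big|\frac yx\Big|\leq C|y|(1+|p|)^{1/2}\leq C\rho_0^{1/2}.\]
This proves $\mu\leq C\rho_0^3$. If $\mu$ is bounded, then $w_1=O(|x|)$, so that $A$ and $B$ are bounded. Moreover, $p=O(|y|^{-2})$ and $v=O(|y|^{-1})$. Hence $f=O(|h|^3)$.
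\end{proof}

Next we embed $U$ into a manifold $\cS$ adapted to $\mu$. Let $\omega_1,\omega_2$ be a basis of $\Lambda$, and put
\[\chi=(\chi_1,\chi_2),\qquad\chi_l=\exp(\omega_lw-\kappa\overline{\omega_l}\,y),\qquad\phi_0=w-\kappa\overline y.\]
Then $\log|\chi_l|=\Re(\omega_l\phi_0)$. The two exponents map the lattice $\{(y,w)=(\omega,\kappa\overline\omega);\,\omega\in\Lambda\}$ onto $(2\pi i\Z)^2$. Fix $\delta>0$ such that $|\omega|>4\delta$ for all $\omega\in\Lambda\setminus\{0\}$. Then $(\alpha,x,\chi)$ identifies the part of $M$ over $|x|<2\delta$ with $\C^*\times\{|x|<2\delta\}\times(\C^*)^2$. The point $o_\alpha=(\alpha,0,0,0)$ corresponds to $x=0$, $\chi=\mathbf 1=(1,1)$.

Let $\cS$ be obtained from $M$ by blowing up the curve $\{o_\alpha;\,\alpha\in\C^*\}$ and removing the proper transform of $\{x=0\}$. Explicitly, $\cS$ is the union of $M\setminus\{x=0\}$ and of the chart
\[\{(\alpha,x,\sigma)\in\C^*\times\C\times\C^2;\ |x|<2\delta,\ \mathbf 1+x\sigma\in(\C^*)^2\},\]
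glued by $\chi=\mathbf 1+x\sigma$. It contains $U$, and the image of the natural map $\cS\to M$ meets $\{x=0\}$ only in the points $o_\alpha$. We denote the fibres of the submersion $\alpha:\cS\to\C^*$ by $\cS_\alpha$. On each of them $|\phi|^2$ is plurisubharmonic, with Levi form
\begin{equation}\label{levi}
|dw|^2+\kappa^2|dy-\overline\alpha\,dx|^2.
\end{equation}

\begin{lemma}\label{exhaustion}
There is a continuous plurisubharmonic exhaustion function $\Phi\geq0$ on $\cS$ with $\Phi\leq C\mu^2$ on $U$. For each $\alpha$, the function $e^\Phi+|\phi|^2$ is strictly plurisubharmonic on $\cS_\alpha$ outside a compact set.
\end{lemma}

\begin{proof}
Let $G$ be a Green function of $E$. Thus $G-\log|x|$ is smooth near $0$, and $G+\frac\kappa2|x|^2$ is harmonic on $\C\setminus\Lambda$. With $a=1+|\omega_1|+|\omega_2|$ and positive constants $K_1,K_2$ put
\begin{align*}
\Phi_1&=a|\phi|+\tfrac\kappa2a^2|\alpha|^2-G(x)&&\text{for }x\neq0,\\
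\Phi_2&=\log|\sigma|+|x|^2+K_1(1+|\alpha|^2)&&\text{for }|x|<2\delta,\\
\Phi_3&=K_2(1+|\alpha|^2)+|\alpha|^{-1}.
\end{align*}
Clearly $\Phi_2$ and $\Phi_3$ are plurisubharmonic. So is $\Phi_1$. Indeed, it is the supremum over $|\lambda|=a$ of the functions $\Re(\lambda\phi)+\frac\kappa2|\lambda\alpha|^2-G$, and locally these differ from $\frac\kappa2|x+\lambda\alpha|^2$ by pluriharmonic functions.

Let $\mathcal B=\{|x|\leq\delta,\ |\phi_0|\leq1\}\subseteq\cS$. Since $\phi_0=0$ where $x=0$, this is a neighbourhood of $\{x=0\}$. For $0<|x|\leq\delta$ we have
\begin{align*}
\Phi_1&=a|\phi_0|-\log|x|+O(1+|\alpha|^2),\\
\Phi_2&=\log|\chi-\mathbf 1|-\log|x|+|x|^2+K_1(1+|\alpha|^2).
\end{align*}
Here $\log|\chi-\mathbf 1|\leq(a-1)|\phi_0|+C$, and $\log|\chi-\mathbf 1|\geq-C$ if $|\phi_0|=1$. So we can choose first $K_1$, then $K\geq1$, and then $K_2$ such that
\begin{align*}
\Phi_1&<\Phi_2&&\text{if }0<|x|\leq\delta,\ |\phi_0|=1,\\
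\Phi_2&<\Phi_1&&\text{if }|x|=\delta,\ |\phi_0|\geq K(1+|\alpha|^2),\\
\Phi_1,\Phi_2&<\Phi_3&&\text{if }|x|=\delta,\ |\phi_0|\leq K(1+|\alpha|^2).
\end{align*}
Define $\Phi=\max\{\Phi_1,\Phi_2,\Phi_3\}$, where $\Phi_1$ is omitted on $\mathcal B$ and $\Phi_2$ is omitted outside $\{|x|<\delta\}$. By the three inequalities, each of these two functions is dominated by the remaining ones near the boundary of the set where it is used. Hence $\Phi$ is continuous and plurisubharmonic.

On a sublevel set of $\Phi$ the functions $|\alpha|^{\pm1}$ are bounded. Outside the interior of $\mathcal B$ also $\phi$ and $1/|x|$ are bounded there. In $\mathcal B$ the coordinate $\sigma$ is bounded, and $\chi$ stays in a compact subset of $(\C^*)^2$. So $\Phi$ is an exhaustion.

On $U$ we have $|w|\leq C\mu$ and $\Phi_3\leq C\mu^2$. Outside $\mathcal B$ either $|x|>\delta$ or $|y|+|w|\geq1/C$. Thus $1/|x|\leq C\mu$ and $\Phi_1\leq C\mu^2$ there. Finally, $|\chi-\mathbf 1|\leq(|y|+|w|)e^{C(1+|w|)}$ gives $\Phi_2\leq C\mu^2$.

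Now fix $\alpha$. The set $\{\Phi=\Phi_3\}$ is compact in $\cS_\alpha$. Outside it, $\Phi$ is locally one of $\Phi_1$, $\Phi_2$, $\max\{\Phi_1,\Phi_2\}$, with $\sigma\neq0$ whenever $\Phi_2$ occurs. The Levi form of $\Phi_1$ is at least $\frac\kappa2|dx|^2$, so $e^{\Phi_1}+|\phi|^2$ is strictly plurisubharmonic by \eqref{levi}. The Levi form of $\Phi_2$ degenerates only in the radial direction of $\sigma$, in which $\partial\Phi_2\neq0$. So $e^{\Phi_2}$ is strictly plurisubharmonic as well. This proves the last assertion.
\end{proof}

\begin{lemma}\label{stein}
If $\alpha\notin\Z$, then $\cS_\alpha$ is a Stein manifold.
\end{lemma}

\begin{proof}
A complex manifold with a continuous exhaustion function which is strictly plurisubharmonic outside a compact set is holomorphically convex, by the theorem of Grauert and Narasimhan \cite{Narasimhan}. It is then Stein unless it contains a compact analytic set of positive dimension. In view of Lemma \ref{exhaustion}, it suffices to exclude an irreducible set $\Gamma\subseteq\cS_\alpha$ of this kind.

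The function $|\phi|^2$ is constant on $\Gamma$, so \eqref{levi} vanishes along $\Gamma$. The subset $\{x=0\}$ of $\cS_\alpha$ is a copy of $\C^2$ and cannot contain $\Gamma$. Hence the image of $\Gamma$ in $M$ is a compact analytic set which contains a piece of an orbit of the holomorphic vector field $\partial_x+\overline\alpha\partial_y$. By the identity theorem it contains the whole orbit. This orbit meets $\{x=0\}$, and it can do so only at $o_\alpha$. So it consists of the points $(\alpha,x,\overline\alpha x,0)$, $x\in\C$, and it returns to $o_\alpha$ for every $x\in\Lambda$. Thus $\overline\alpha\Lambda\subseteq\Lambda$, and $\alpha\in\Z$ by \eqref{noCM}.
\end{proof}

The following theorem collects what will be used later.

\begin{theorem}\label{dichotomy}
There is a continuous plurisubharmonic function $\Phi$ on $U$ with $0\leq\Phi\leq C\rho_0^6$ whose sublevel sets have bounded $|\alpha|^{\pm1}$, and the following hold.
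\begin{itemize}
\item[i)] For $k\in\Z\setminus\{0\}$ the function $\rho_0$ is bounded on the algebraic curve
\[\gamma_k(x)=\big(k,\,x,\,kx,\,k\zeta(x)-\zeta(kx)\big),\qquad x\in E,\ kx\neq0.\]
\item[ii)] For $c>0$ and $\alpha_0\in\C\setminus\Z$ there is a smooth real function $\beta$ on $U$ which is bounded on $\{\Phi\leq c\}$. Its Levi form is non-negative on this set, and it is at least $|dy|^2$ at those points of the set where $\alpha$ lies in some neighbourhood of $\alpha_0$.
\end{itemize}
\end{theorem}

\begin{proof}
We take $\Phi$ from Lemma \ref{exhaustion}. The bound follows from Lemma \ref{comparison}.

i) The function $k\zeta(x)-\zeta(kx)=k\zeta_0(x)-\zeta_0(kx)$ is elliptic. For the representatives $x$ and $kx$ we have $w=0$. So $\phi=0$ on the curve, and $\mu$ is bounded away from $x=0$. For small $x$ these representatives have least modulus, and $\mu\leq2|k|+1$. Now apply Lemma \ref{comparison}.

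ii) The set $K=\{\Phi\leq c\}\subseteq\cS$ is compact. By Lemma \ref{stein} there is a smooth function $b$ on $\cS$ whose restriction to $\cS_{\alpha_0}$ is strictly plurisubharmonic. Fix a Hermitian metric $\|\cdot\|$ on $\cS$. For some $\varepsilon>0$ the Levi form of $b$ is at least $2\varepsilon\|\cdot\|^2-C|d\alpha|^2$ on $K\cap\{|\alpha-\alpha_0|\leq\varepsilon\}$. Let $\vartheta(\alpha)\geq0$ be smooth, supported in $|\alpha-\alpha_0|<\varepsilon$, and equal to $1$ near $\alpha_0$. On $K$ the Levi form of $\vartheta^2b$ is at least
\[2\varepsilon\vartheta^2\|\cdot\|^2-C\vartheta\|\cdot\|\,|d\alpha|-C|d\alpha|^2\geq\varepsilon\vartheta^2\|\cdot\|^2-C'|d\alpha|^2.\]
Since $dy$ is bounded on $K$, a large multiple of $\vartheta^2b+C'|\alpha|^2$ has the required properties.
\end{proof}

\section{Surjectivity of differential operators and Diophantine equations}\label{diophantine}

Let $q\neq0$ be a real polynomial in $r\geq1$ variables and let $n\geq6r+1$. Multiplying $q$ by $2\alpha_1-1$ does not change its integer zeros, so we assume that $q$ has zeros in $(\C^*)^r$. We construct $P$ in three steps.

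\emph{Step 1.} Let $\mathcal V$ be the manifold of all $(u_1,\ldots,u_r)\in U^r$ whose entries have the same coordinate $y$, and write $\alpha_j=\alpha(u_j)$. The affine algebraic set
\[V=\{q(\alpha_1,\ldots,\alpha_r)=0\}\subseteq\mathcal V\]
has pure dimension $3r$. Put $t=h^{288}$, and let $\mathbf f:V\to\C^{9r}$ consist of the $96$th powers of the components of $f(u_1),\ldots,f(u_r)$. The map $(t,\mathbf f)$ is proper. By Lemma \ref{projection} there is a real $3r\times9r$ matrix $L$ such that $z=L\mathbf f$ satisfies $|\mathbf f|\leq C(1+|t|+|z|)$ on $V$. Consequently,
\begin{equation}\label{power}
C^{-1}\rho(t,z)\leq\max_j\rho_0(u_j)^{96}\leq C\rho(t,z)\quad\text{on }V.
\end{equation}
The map $(t,z)$ sends $V$ finitely onto the zero set of a real polynomial $P_0$ on $\C^{1+3r}$. By B\'ezout's inequality we can take $P_0$ of degree $m_0$ bounded in terms of $r$ and $\deg q$. Let $m\geq1$ be its degree in $z$.

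\emph{Step 2.} After multiplying $L$ by a suitable invertible real matrix, the coefficient of $z_{3r}^m$ in $P_0$ is a non-zero polynomial in $t$. Choose $t_1\in\R$ where it does not vanish. With a real number $N$ put
\[\tau=iN+\frac1{t-t_1},\qquad\tilde z=\frac z{t-t_1},\qquad P_1(\tau,\tilde z)=\frac{P_0(t,z)}{(t-t_1)^{m_0}}.\]
Then $P_1=\sum_{|\nu|\leq m}c_\nu(\tau)\tilde z^\nu$ is a polynomial with $\deg c_\nu\leq m_0-|\nu|$. The coefficient $c_*$ of $\tilde z_{3r}^m$ has degree exactly $m_0-m$. We choose $N$ such that $c_*$ has no real zeros. Thus
\begin{equation}\label{coefficients}
|c_\nu(\tau)|\leq C|c_*(\tau)|(1+|\tau|)^{m-|\nu|}\quad\text{if $\tau$ is real or $|\tau|$ is large.}
\end{equation}
Note also that $\rho(\tau,\tilde z)/\rho(t,z)$ is bounded from above and below.

\emph{Step 3.} Write $\xi=(\tau,\theta,a,b,\eta)\in\C\times\C\times\C^{3r-1}\times\C^{3r-1}\times\C^{n-6r}=\C^n$ and put
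\[H(\xi)=\theta^4+\sum_{l\neq2}\xi_l^2,\qquad P_2(\xi)=P_1\big(\tau,\,a+ib,\,H(\xi)\big).\]
The term of $P_2$ with index $\nu$ has degree at most $m_0+3\nu_{3r}$. So the principal part of $P_2$ is a multiple of $\tau^{m_0-m}\theta^{4m}$. We let $P$ be the multiple of $P_2\overline{P_2}$ whose principal part is $\xi_1^{2(m_0-m)}\xi_2^{8m}$.

\begin{theorem}\label{main}
The polynomial $P$ has real coefficients, its principal part is a monomial in $\xi_1,\xi_2$, and its degree is bounded in terms of $r$ and $\deg q$. If $q$ has rational coefficients, then $P$ can be chosen with rational coefficients and computed from $q$ and $n$. For every grooved set $X\subseteq\R^n$ the following are equivalent.
\begin{itemize}
\item[i)] $P(D)$ is surjective on $C^\infty(X)$.
\item[ii)] $P(D)$ is surjective on $\mathscr{D}'(X)$.
\item[iii)] $q$ has no zero in $(\Z\setminus\{0\})^r$.
\end{itemize}
\end{theorem}

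\begin{proof}
The first sentence is clear from the construction. If $q$ is rational, then $V$ is defined over $\Q$, and $L$, $t_1$, $N$ can be taken rational. They are found by enumeration, since the requirements on them are decidable by Tarski's theorem. The polynomial $P_0$ is computed by elimination.

\emph{Equivalence of i) and ii).} It suffices to verify the hypothesis of Theorem \ref{criteria} iii). Let $\xi$ be real and large, and let $\sigma\in\{0\}\times\C^{n-1}$ satisfy $|\sigma|\leq\varepsilon|\xi|^{1/2}$ with small $\varepsilon$. Then
\[|H(\xi+\sigma)-H(\xi)|\leq C\big(|\theta|^3|\sigma|+|\sigma|^4+|\xi||\sigma|\big)\leq H(\xi)/2,\]
so that $|H(\xi+\sigma)|\geq|\xi|^2/4$. By \eqref{coefficients}, the quotient of any other term of $P_2(\xi+\sigma)$ and the term $c_*(\tau)H(\xi+\sigma)^m$ is $O(|\xi|^{-1})$. Hence $|P_2(\xi+\sigma)|$ is bounded from below. The same follows for $\overline{P_2}$ and for $P$.

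\emph{Proof that iii) implies i).} By Theorem \ref{criteria} i) it suffices to show that $P_2$ admits barriers. The map $(\tau,\tilde z)$ sends $V'=V\cap\{t\neq t_1\}$ finitely onto $\{P_1=0,\ \tau\neq iN\}$. Therefore
\[Z=\big\{(u,\xi)\in V'\times\C^n;\ (\tau(u),\tilde z(u))=(\xi_1,\,a+ib,\,H(\xi))\big\}\]
projects finitely onto $\{P_2=0,\ \xi_1\neq iN\}$.

We claim that $\rho(\tau,\tilde z)\leq C\rho(\xi)^4$ on $Z$. For bounded $\tau$ this holds because $H$ has degree $4$. For large $\tau$, the equation $P_1=0$ and \eqref{coefficients} give $|\tilde z_{3r}|\leq C(|\tau|+|a+ib|)$, and so even $\rho(\tau,\tilde z)\leq C\rho(\xi)$. Put $\Phi_*=\max_j\Phi(u_j)$. By Theorem \ref{dichotomy} and \eqref{power},
\begin{equation}\label{growth}
0\leq\Phi_*\leq C\rho(t,z)^{1/16}\leq C\rho(\xi)^{1/4}\quad\text{on }Z.
\end{equation}

Let $\tau_0\neq iN$ and $c>0$. On $V\cap\{\Phi_*\leq c+2\}$ the point $(\alpha_1,\ldots,\alpha_r)$ stays in a compact subset of $\{q=0\}\cap(\C^*)^r$. By iii), every point of this compact set has a coordinate outside $\Z$. Apply Theorem \ref{dichotomy} ii) with $c+2$ to the corresponding factor, and add finitely many of the resulting functions. We obtain a smooth function $\beta$ on $\mathcal V$ which is bounded on $\{\Phi_*\leq c+2\}$, and whose Levi form is at least $|dy|^2$ near $V\cap\{\Phi_*<c+2\}$.

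As a function of $y$, $\tau$ is a holomorphic map from $E$ to the Riemann sphere. Hence the Levi form of $\log(1+|\tau|^2)$ is at most $C_1|dy|^2$. For large $C_2$ the function
\[\Theta=C_1\beta-\log(1+|\tau|^2)+C_2\]
is therefore plurisubharmonic on $V'\cap\{\Phi_*<c+2\}$ and non-negative where $\tau=\tau_0$. It is bounded from above and tends to $-\infty$ uniformly as $\tau\to\infty$. Choose $\varepsilon>0$ with $\varepsilon\Theta\leq1$, and put
\[\psi=\begin{cases}\max\{\varepsilon\Theta,\ \Phi_*-c\}&\text{if }\Phi_*<c+2,\\ \Phi_*-c&\text{if }\Phi_*>c+1.\end{cases}\]
The two definitions agree on the overlap, so $\psi$ is continuous and plurisubharmonic on $V'$. We have $\psi\geq0$ where $\tau=\tau_0$, $\psi\leq\max\{1,\Phi_*\}$ everywhere, and $\psi=\Phi_*-c$ for large $|\tau|$. By \eqref{growth}, its pull-back to $Z$ satisfies \eqref{psi} with $C$ independent of $c$.

\emph{Proof that i) implies iii).} Assume that $q(k_1,\ldots,k_r)=0$ with non-zero integers $k_j$, and let $k=k_1\cdots k_r$. For $s\in E$ with $ks\neq0$, the points $u_j=\gamma_{k_j}((k/k_j)s)$ have the common coordinate $y=ks$. They define a curve in $V$ on which $\rho(t,z)$ is bounded, by Theorem \ref{dichotomy} i) and \eqref{power}.

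Along this curve $\alpha_j$, $h$, $p$, $A$ are even functions of $s$, while $v$ and $B$ are odd. So $t$ and $z$ are even elliptic functions, that is, rational functions of $\wp(s)$. Thus $\tau$ and $\tilde z$ are rational functions on the Riemann sphere with
\[\tau\text{ non-constant},\qquad P_1(\tau,\tilde z)=0,\qquad|\tilde z|\leq C(1+|\tau|).\]
Choose a coordinate on the sphere in which $\infty$ is neither a zero nor a pole of $\tau$, and write $\tau=T_0/T_1$ with coprime polynomials of degree $e$. For $l<3r$, Lagrange interpolation gives a polynomial $S_l$ of degree less than $e$ such that $S_l/T_0$ is the complex conjugate of $\tilde z_l/\tau$ at each zero of $T_1$. Put
\[a_l=\frac12\Big(\tilde z_l+\frac{S_l}{T_1}\Big),\qquad b_l=\frac1{2i}\Big(\tilde z_l-\frac{S_l}{T_1}\Big).\]
Then $a_l+ib_l=\tilde z_l$. The functions $a_l,b_l$ are finite wherever $\tau$ is, and $a_l/\tau$, $b_l/\tau$ have finite real values at the poles of $\tau$. These poles have order at most $e$. Hence
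\[|(a,b)|\leq C(1+|\tau|),\qquad|\Im(a,b)|\leq C\big(|\Im\tau|+(1+|\tau|)^{1-1/e}\big).\]
Now let $\eta=(0,\ldots,0,\xi_n)$ with arbitrary $\xi_n\in\C$, and let $\theta$ be any solution of $H(\xi)=\tilde z_{3r}$. Then $P_2(\xi)=0$ and $|\theta|\leq C(1+|\tau|+|\xi_n|)^{1/2}$. The points $\xi$ so obtained form an algebraic surface which is finite over the $(\tau,\xi_n)$-plane. Any of its two-dimensional components satisfies the hypothesis of Theorem \ref{criteria} ii), with $\gamma=\max\{1/2,1-1/e\}$. So $X$ is not $P$-convex for supports, and i) fails.
\end{proof}

\begin{corollary}\label{undecidable}
For each $n\geq61$ there are $k,l\in\N$ such that the following holds for every grooved set $X\subseteq\R^n$, in particular for $X=\R^n\setminus\R e_1$. No algorithm decides, given $P\in\Q[\xi_1,\ldots,\xi_n]$ with principal part $\xi_1^k\xi_2^l$, whether $P(D)$ is surjective on $C^\infty(X)$. The same is true for $\mathscr{D}'(X)$.
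\end{corollary}

\begin{proof}
Let $\mathcal A\subseteq\N$ be recursively enumerable but not recursive. By \cite[Theorem 1.1 (ii)]{Sun} there is an integer polynomial $Q$ such that $a\in\N$ belongs to $\mathcal A$ if and only if $Q(a,\alpha_1,\ldots,\alpha_{10})=0$ has an integer solution with $\alpha_{10}\neq0$. Let $q_a$ be the product of the $2^9$ polynomials obtained from $Q(a,\cdot)$ by setting a subset of $\alpha_1,\ldots,\alpha_9$ equal to $0$. If this product vanishes identically, put $q_a=\alpha_1-1$ instead. Then $a\in\mathcal A$ if and only if $q_a$ has a zero in $(\Z\setminus\{0\})^{10}$.

Theorem \ref{main} with $r=10$ yields a computable sequence $(P_a)$ of rational polynomials such that $P_a(D)$ is surjective, on either space, exactly if $a\notin\mathcal A$. Their degrees are bounded, so only finitely many principal parts occur. For at least one of them, the set of all $a\in\mathcal A$ for which $P_a$ has this principal part is not recursive.
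\end{proof}

\begin{corollary}\label{semialgebraic}
For each $n\geq7$ there is $m_*$ such that the following holds for every grooved set $X\subseteq\R^n$. The real polynomials $P$ of degree at most $m_*$ for which $P(D)$ is surjective on $C^\infty(X)$ do not form a semialgebraic set. The same is true for $\mathscr{D}'(X)$.
\end{corollary}

\begin{proof}
Take $r=1$ and $q=\alpha_1-\lambda$ with $\lambda\in\R$, and let $m_*$ be the resulting bound for $\deg P$. As the degree of $P_0$ is bounded, all requirements on $L$, $P_0$, $t_1$, $N$ are first order statements about real numbers. By the Tarski--Seidenberg theorem, the pairs $(\lambda,P)$ for which $P$ arises from $q$ by some such choice form a semialgebraic set, and every $\lambda$ occurs in it. If surjectivity were a semialgebraic property, then so would be the set of $\lambda$ which occur with a non-surjective $P(D)$. By Theorem \ref{main} this set is $\Z\setminus\{0\}$.
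\end{proof}

\begin{remark}
a) The consistency of ZFC and the Riemann hypothesis are each equivalent to the unsolvability of a Diophantine equation which can be written down, see \cite{DMR}. By Theorem \ref{main} and the product used for Corollary \ref{undecidable}, each of them is equivalent to the surjectivity of a specific operator with constant rational coefficients on the complement of a line.

b) We have no reason to believe that the dimensions $61$ and $7$ are optimal. In particular, our results leave room for an effective characterization of $P$-convexity for supports in $\R^3$.
\end{remark}

\end{document}
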